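# Repulsive multi-body interactions: zero-freeness up to the local lemma threshold, and divergence of the Mayer series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zero-free discs for multi-body hard-core gases cannot in general be much larger than for pair interactions. We show that near the positive real axis the situation is very different. The independence polynomial of a $k$-uniform linear hypergraph of maximum degree $\Delta$ has no zeros in a sector of radius $(25k\Delta)^{-1/(k-1)}$ whose angle does not depend on $\Delta$. A similar theorem for arbitrary constraints gives deterministic approximate counting for linear $k$-SAT and for colourings of linear hypergraphs, within a factor $O(k^2)$ of the degree bound of the Lovász local lemma. In the continuum, we prove that gases with repulsive, integrable $k$-body interactions of any range have analytic pressure at small positive activity. Nevertheless, their Mayer and virial series can have radius of convergence zero.

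## 1. Results

Throughout, $k\ge2$, and $p^X=\prod_{v\in X}p_v$. A hypergraph is *linear* if any two edges share at most one vertex.

### 1.1 Hypergraph independence polynomials

For a finite hypergraph $H=(V,E)$, let $Z_H(\lambda)=\sum_X\lambda^X$, summed over the sets $X\subseteq V$ that contain no edge. Let $\mu_p(X)=p^X(1-p)^{V\setminus X}$ be the product measure with complex parameters $p_v$, and put
$$P_H(p)=\mu_p(X\text{ contains no edge})=(1-p)^V\,Z_H\big(p/(1-p)\big).$$

Galvin, McKinley, Perkins, Sarantis and Tetali [GMPST] and Bencs and Buys [BB] proved that $Z_H$ has no zeros in a disc of radius about $1/(\mathrm e\Delta)$. Neumann [N1, N2] extended this to general multi-body lattice gases. These radii do not improve when the edges are large.

It was conjectured in [GMPST] that $k$-uniform linear hypergraphs have a zero-free disc of radius $c_k\Delta^{-1/(k-1)}$. Zhang [Zh] disproved this by finding zeros of size $O(\log\Delta/\Delta)$. Near the positive axis, the best zero-free region I know of reaches activities of order $\Delta^{-2/k}$ [LWYY]. Our first theorem shows that the conjectured radius is correct in a sector.

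**Theorem A.** *Let $H$ be $k$-uniform with maximum degree at most $\Delta$. Put $\kappa=k-1$ if $H$ is linear, and $\kappa=\lceil k/2\rceil$ in general. Let $x_0=(25k\Delta)^{-1/\kappa}$. Then $P_H(p)\neq0$ whenever $|p-x|\le x/(25k)$ for some $x\in(0,x_0]$. In particular,*
$$Z_H(\lambda)\ne0\qquad\text{for }|\lambda|\le (25k\Delta)^{-1/\kappa},\quad |\arg\lambda|\le\frac1{25k}.$$

Both exponents match the hardness bounds in Theorem C below.

### 1.2 General constraints and counting

Let $\xi_v$, $v\in V$, be independent random variables with positive laws $\pi_v$ on finite sets $\Omega_v$. A *linear instance of width $k$* is a linear hypergraph $(V,E)$ with nonempty edges of size at most $k$, together with sets $A_e\subseteq\prod_{v\in e}\Omega_v$ of forbidden tuples. Regard the $A_e$ as events and put
$$P(u)=\sum_{J\subseteq E}(-1)^{|J|}\,u^{|\bigcup J|}\,\Pr\Big(\bigcap_{e\in J}A_e\Big).$$
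Thus $P(0)=1$, and $P(1)$ is the probability that no constraint is violated.

**Theorem B.** *There is an absolute constant $c>0$ with the following property. If a linear instance of width $k$ satisfies*
$$\sum_{e\ni v}\Pr(A_e\mid\xi_v=a)\le c/k^3\qquad\text{for all }v\in V,\ a\in\Omega_v,$$
*then $P(u)\ne0$ whenever $|u-x|\le x/(100k)$ for some $x\in(0,1]$.*

**Theorem C.** *Fix $k$ and a bound $\Delta$ on the degrees.*

1. *There is a deterministic fully polynomial approximation scheme (FPTAS) for the number of solutions of instances as in Theorem B, with uniform variables on domains of bounded size. This includes proper $q$-colourings of $k$-uniform linear hypergraphs for $\Delta\le c\,q^{k-1}/k^3$, and linear $k$-SAT for $\Delta\le c\,2^{k-1}/k^3$.*
2. *Fix a rational $\lambda>0$, put $x=\lambda/(1+\lambda)$, and consider either class of hypergraphs in Theorem A. If $\Delta x^\kappa\le1/(25k)$, then $Z_H(\lambda)$ has an FPTAS. If $\lambda\le1$ and $(\Delta-1)x^\kappa>64$, it has no randomised scheme (FPRAS) unless $\mathrm{NP}=\mathrm{RP}$.*

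The counting local lemma of Liu, Wang, Yin, Zhang and Zhou [LWYZZ] is optimal up to constants for general instances. It reaches $\Delta\asymp q^{(k-1)/2}/k$ for colourings and $\Delta\asymp2^{k/2}/k$ for $k$-SAT. The earlier algorithms designed for colouring linear hypergraphs either stop near the same square-root barrier [FGW] or need $q\gtrsim\log|V|$ [FA].

Galanis, Guo and Wang [GGW] conjectured that the threshold for linear hypergraphs is $\Delta\approx q^{k-1}$ up to factors polynomial in $k$, and proved nearly matching hardness. Part 1 proves the algorithmic half of their counting conjecture. Qiu and Wang [QW] raised the analogous possibility for general constraints of small overlap.

For independent sets in linear hypergraphs at $\lambda=1$, part 2 improves the range $\Delta=O(2^k/k^2)$ of Hermon, Sly and Zhang [HSZ] to $\Delta\le 2^k/(50k)$, with a deterministic algorithm. For general $k$-uniform hypergraphs with $k$ odd, it improves the activity $\Delta^{-2/k}$ of [LWYY, LWYZZ] to the optimal order $\Delta^{-2/(k+1)}$.

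### 1.3 Continuum gases

Let $(\Lambda,dy)$ be a measure space of finite positive mass $|\Lambda|$. Let $\phi_j:\Lambda^j\to[0,\infty]$, $2\le j\le k$, be symmetric measurable potentials, and put
$$Z_\Lambda(z)=\sum_{n\ge0}\frac{z^n}{n!}\int_{\Lambda^n}\exp\Big(-\sum_{S\subseteq[n],\ 2\le|S|\le k}\phi_{|S|}(y_S)\Big)dy .$$

For repulsive pair potentials, integrability of $1-\mathrm e^{-\phi_2}$ implies that the Mayer series converges and that the pressure is analytic at small $z$ [Ru]. The multi-body results I know of assume finite range [Mo, HPP] or a dominating pair repulsion, such as a hard core [PS, RS]. Neumann [N2] asks whether the theorem of Helmuth, Pappik and Perkins [HPP] extends to more general systems.

Put $r=\max(1,k-2)$ and
$$C_{j,i}=\sup_{y_1,\dots,y_i}\int\big(1-\mathrm e^{-\phi_j(y)}\big)\,dy_{i+1}\cdots dy_j,$$
$$\Gamma(t)=\sum_{j=2}^k\ \sum_{i=1}^{\min(j-1,r)}\binom{r-1}{i-1}\frac{C_{j,i}\,t^{j-i}}{(j-i)!}.$$
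Assume that the $C_{j,i}$ occurring in $\Gamma$ are finite.

**Theorem D.** *$Z_\Lambda$ has no zeros in the sector*
$$\mathcal S=\Big\{z\neq0:\ \Gamma(|z|)<\tfrac1{25k},\ |\arg z|<\tfrac1{25k}\Big\}.$$
*For translation-invariant potentials on $\mathbb R^d$, with $C_{j,i}$ computed over $\mathbb R^d$, the pressure $\lim|\Lambda|^{-1}\log Z_\Lambda(z)$ along cubes exists and is analytic in $\mathcal S$.*

For $k=3$ we have $\Gamma(t)=C_{2,1}t+C_{3,1}t^2/2$, so plain integrability suffices. Repulsive lattice gases with soft interactions are also covered: take counting measure and $\phi_2(y,y)=\infty$.

The sector cannot be replaced by a disc.

**Theorem E.** *For every $d\ge1$ there is a bounded, nonnegative, Euclidean-invariant three-body potential on $\mathbb R^d$, with $C_{3,1}$ and $C_{3,2}$ finite, whose Mayer and virial series have radius of convergence zero. As the cube $\Lambda$ grows, the distance from $0$ to the zeros of $Z_\Lambda$ tends to zero.*

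So for repulsive multi-body forces, the classical conclusion of analyticity at low activity survives, while convergence of the classical expansion does not. Attractive interactions are not treated here, and the constants are not optimised.

### 1.4 Method

The proofs in [GMPST, BB, N1] show that every system obtained by deleting and shrinking edges has a nonzero partition function. This is too much to ask at our activities, since shrinking can produce graphs of degree $\Delta$.

We use only *upper* bounds for these auxiliary systems. Among all of them, we maximise the ratio of the complex partition function to a real one at slightly lower density, with a small reward for intact edges. Local moves show that the maximiser is the original system, which therefore has a nonzero partition function. The basic estimate decomposes an event according to the first violated constraint, as in [N1] and in Håstad's switching lemma [Hå].

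## 2. A criterion for hypergraphs

**Proposition 1.** *Let $H=(V,E)$ have nonempty edges of size at most $k$. Let $\delta=1/(25k)$, let $x\in(0,1]^V$, and let $r\ge0$ be an integer. Put*
$$w(e)=\max\{x^g:\ g\subseteq e,\text{ and } g=e\text{ or }|g|>r\}.$$
*Suppose that*

* *(a) $\sum_{e\ni v}w(e)\le\delta$ for every $v$;*
* *(b) $\sum_{h\in E:\,h\ni v,\,h\ne e}x^{h\setminus g}\le\delta$ whenever $v\in g\subsetneq e\in E$ and $|g|\le r$.*

*Then $P_H(p)\ne0$ whenever $|p_v-x_v|\le\delta x_v$ for all $v$.*

**Proof.** Fix such a $p$. Put $\varepsilon=1/(9k)$ and $s=(1-\varepsilon)x$. For a down-closed family $I$ and sets $B\subseteq B'$, monotonicity gives
$$\mu_s(B'\subseteq X,\ I)\le s^{B'\setminus B}\,\mu_s(B\subseteq X,\ I).\tag{1}$$

A *state* $G$ either deletes an edge $e$ or assigns to it a subset $g_e\subseteq e$, for each $e\in E$. A non-deleted edge is called

* *intact* if $g_e=e$;
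* *large* if $g_e\ne e$ and $|g_e|>r$;
* *small* otherwise.

Let $I_G$ be the family of sets $X$ that contain none of the $g_e$. If some $g_e$ is empty, then $I_G=\varnothing$. Otherwise $\mu_s(I_G)>0$, and we define the *score* of $G$ as
$$\exp(\Phi(G))\frac{|\mu_p(I_G)|}{\mu_s(I_G)},\qquad \Phi(G)=3\sum_{e\text{ intact}}w(e)-3\sum_{e\text{ large}}w(e).$$

Let $G$ be any state of maximal score. Deleting all edges gives score $1$, so
$$m:=|\mu_p(I_G)|/\mu_s(I_G)>0.$$
It suffices to show that every edge is intact in $G$.

**The basic estimate.** Suppose that $G'$ differs from $G$ only on edges meeting a set $B$. We claim that
$$|\mu_p(B\subseteq X,\ I_{G'})|\le m\,(3/2)^{|B|/k}\,\mu_s(B\subseteq X,\ I_{G'}).\tag{2}$$

Let $G''$ be obtained from $G'$ by removing $B$ from every assigned subset. Then $\mu_t(B\subseteq X,\ I_{G'})=t^B\mu_t(I_{G''})$ for $t=p,s$. By (a), $\Phi(G)-\Phi(G'')\le6\delta|B|$. Maximality therefore gives
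$$|\mu_p(I_{G''})|\le m\exp(6\delta|B|)\,\mu_s(I_{G''}),$$
which also holds if $I_{G''}$ is empty. Now (2) follows from
$$\Big(\frac{1+\delta}{1-\varepsilon}\exp(6\delta)\Big)^k\le\exp\Big(\frac7{25}+\frac2{17}\Big)<\frac32 .$$

**Step 1: no edge is deleted.** Suppose $e$ is deleted, and let $G'$ make it intact. Write $w=w(e)\in(0,1/50]$. We have $I_{G'}=I_G\setminus\{e\subseteq X\}$, so (1) and (2) give
$$|\mu_p(I_{G'})|\ge m(1-\tfrac32w)\,\mu_s(I_G)\ge m(1-\tfrac32w)\,\mu_s(I_{G'}).$$
The score is multiplied by at least $\exp(3w)(1-\frac32w)>1$, a contradiction.

**Step 2: no edge is large.** Suppose $e$ is large, and let $G'$ delete it. By (1),
$$y:=\mu_s(g_e\subseteq X\mid I_{G'})\le w=w(e).$$
The family $I_{G'}$ is the disjoint union of $I_G$ and $\{g_e\subseteq X\}\cap I_{G'}$. By (2),
$$|\mu_p(I_{G'})|\ge m\,(1-y-\tfrac32y)\,\mu_s(I_{G'}).$$
The score is multiplied by at least $\exp(3w)(1-\frac52w)>1$, a contradiction.

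**Step 3: no edge is small.** Suppose $v\in g_e$ for a small edge $e$. Let $e_1,\dots,e_n$ be the small edges whose assigned sets $g_1,\dots,g_n$ contain $v$. Let $h_1,\dots,h_l$ be the intact edges containing $v$. Consider three events, none of which depends on whether $v\in X$:

* $F$: the set $X$ contains no $g_e$ with $v\notin g_e$;
* $S$: the set $X\cup\{v\}$ contains some $g_i$;
* $T$: the set $X\cup\{v\}$ contains some $h_j$.

For $t=p,s$, put $a_t=\mu_t(F\cap S)$ and $b_t=\mu_t(F\cap S\cap T)$.

Let $G_i$ be obtained from $G$ by deleting $e_i,\dots,e_n$ and all the $h_j$. Let $G_{ij}$ be $G_i$ with $h_1,\dots,h_{j-1}$ restored. Decomposing according to the first $g_i$ and the first $h_j$ contained in $X$ gives
$$t_va_t=\sum_i\mu_t(g_i\subseteq X,\ I_{G_i}),\qquad t_vb_t=\sum_{i,j}\mu_t(g_i\cup h_j\subseteq X,\ I_{G_{ij}}).$$
These states differ from $G$ only on edges containing $v$, so (2) applies to every term. Since $|p_v|\ge s_v$, we get
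$$|a_p|\le\tfrac32\,m\,a_s,\qquad|p_vb_p|\le\tfrac94\,m\,s_vb_s.\tag{3}$$
Moreover $I_{G_{ij}}\subseteq I_{G_i}$ and $h_j\ne e_i$. Hence (1) and (b) give
$$b_s\le\delta a_s.\tag{4}$$

Now let $G^-$ be obtained from $G$ by deleting all the $e_i$, and $G^+$ by replacing each $g_i$ with $g_i\setminus\{v\}$. Neither move changes $\Phi$, so
$$|\mu_p(I_{G^\pm})|\le m\,\mu_s(I_{G^\pm}).\tag{5}$$
Directly from the definitions,
$$\mu_t(I_{G^-})-\mu_t(I_G)=t_v(a_t-b_t),\qquad\mu_t(I_{G^-})-\mu_t(I_{G^+})=a_t-t_vb_t.$$
Consequently
$$\mu_t(I_G)=(1-x_v)\mu_t(I_{G^-})+x_v\mu_t(I_{G^+})+(x_v-t_v)a_t+(1-x_v)t_vb_t.\tag{6}$$

Take absolute values in (6) at $t=p$, apply (3) and (5), and divide by $m$. Then subtract (6) at $t=s$ and use (4). This yields
$$0\le\big(\tfrac32\delta-\varepsilon\big)x_va_s+\tfrac54(1-x_v)s_vb_s\le\big(\tfrac{11}4\delta-\varepsilon\big)x_va_s .$$
Since $\frac{11}{100}<\frac19$, we conclude that $a_s=0$. Thus $F\cap S=\varnothing$ and $I_{G^-}=I_G$. But then $G^-$ is a maximiser with a deleted edge, contrary to Step 1. ∎

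**Proof of Theorem A.** Take $x\le x_0$ constant.

If $H$ is linear, take $r=k-1$. The sums in (a) and (b) are at most $\Delta x^k$ and $\Delta x^{k-1}$.

In general, take $r=\lceil k/2\rceil-1$. The sums are at most $\Delta x^{r+1}$ and $\Delta x^{k-r}$, and both exponents are at least $\lceil k/2\rceil$.

In both cases Proposition 1 applies. Finally, suppose $\lambda\neq0$ and $|\arg\lambda|\le\delta$. Then $p=\lambda/(1+\lambda)$ satisfies $|p|\le|\lambda|$ and $|\arg p|\le\delta$. So $|p-x|\le\delta x$ for $x=|p|$. ∎

## 3. Linear instances: proof of Theorem B

Inequality (1) is no longer available. We will instead deduce from maximality that the maximiser satisfies a local lemma condition.

Put $\delta=c/k^3$, $\varepsilon=1/(10k)$, $\eta=\varepsilon/10$ and $s=1-\varepsilon$. Constants in $O(\cdot)$ are absolute, and $c$ is chosen small in terms of them.

For $x<1$, give each variable a new value of probability $1-x$ that occurs in no forbidden tuple, and scale the other probabilities by $x$. This preserves the hypothesis and replaces $P(u)$ by $P(xu)$. So it suffices to treat $|u-1|\le\eta$. Fix such a $u$. Below, $t$ stands for either $u$ or $s$.

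Add a symbol $*$ to each domain. Let $\mu_t$ be the product measure giving weight $1-t$ to $*$ and weight $t\pi_v(a)$ to $a\in\Omega_v$. Tuples containing $*$ are never forbidden. By inclusion–exclusion,
$$P(t)=\mu_t(\text{no constraint is violated}).$$

**States.** A state $G$ assigns to each edge $e$ a scope $g_e\subseteq e$ and a forbidden set $T_e\subseteq\prod_{v\in g_e}\Omega_v$. We require $T_e\subseteq A_e$ if $g_e=e$. Let $I_G$ be the event that none of these constraints is violated. Write $\pi$ for products of the $\pi_v$. When $I_G\ne\varnothing$, define the score
$$\exp(\Phi(G))\frac{|\mu_u(I_G)|}{\mu_s(I_G)},\qquad\Phi(G)=3\sum_{e:\,g_e=e}\pi(T_e).$$

Let $G$ be a maximiser. Its score is at least $1$, so $\mu_u(I_G)\neq0$ and we may define
$$\nu_t(\cdot)=\mu_t(\cdot)/\mu_t(I_G).$$
For a partial assignment $\sigma$, with $*$ allowed, let $\nu_t(D\mid\sigma)$ be the $\nu_t$-measure of the configurations that lie in $D$ after being overwritten by $\sigma$. For $B\subseteq V$, let $F_B$ be the event that all constraints of $G$ with $g_e\cap B=\varnothing$ are satisfied.

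**Basic estimates.** Substituting $\sigma$ into the constraints of a state gives another state. Also $\sum_{e\ni v}\pi(A_e)\le\delta$ for every $v$. So if $G'$ differs from $G$ only on edges meeting $B$, and $\sigma$ is an assignment on $B$, maximality gives
$$|\nu_u(I_{G'}\mid\sigma)|\le\exp(3\delta|B|)\,\nu_s(I_{G'}\mid\sigma).\tag{7}$$

Now let $|B|\le k$, and let $\mathcal C$ be a set of constraints of $G$ whose scopes meet $B$. Let $D$ be the event that $F_B$ holds and some member of $\mathcal C$ is violated. Then, for every assignment $\sigma$ on $B$,
$$|\nu_u(D\mid\sigma)|\le2\,\nu_s(D\mid\sigma).\tag{8}$$
To see this, decompose $D$ according to the first violated $e\in\mathcal C$ and the values $\tau$ on $g_e\setminus B$. Each term has the form
$$t^{|g_e\setminus B|}\,\pi(\tau)\,\nu_t(I_{G'}\mid\sigma,\tau),$$
where $G'$ is $G$ with some constraints meeting $B$ emptied. Apply (7) on $B\cup g_e$, and use $(|u|/s)^k\exp(6\delta k)\le2$.

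**Step 1: values are rarely blocked.** Call $(v,a)$ *blocked* in a configuration if resetting $\xi_v$ to $a$ violates a constraint whose scope contains $v$. Put
$$D_t(v,a)=\nu_t\big(F_{\{v\}},\ (v,a)\text{ blocked}\big)=\nu_t(F_{\{v\}})-\nu_t(I_G\mid\xi_v=a).$$
By (8), $|D_u(v,a)|\le2D_s(v,a)$.

Fix $v$ and let $\bar D_t=\sum_a\pi_v(a)D_t(v,a)$. Conditioning on $\xi_v$ gives
$$1=\nu_t(F_{\{v\}})-t\bar D_t=\sum_a\pi_v(a)\,\nu_t(I_G\mid\xi_v=a)+(1-t)\bar D_t.\tag{9}$$
Using (9) at $t=u$ and $t=s$, together with (7), we get
$$1\le\exp(3\delta)(1-\varepsilon\bar D_s)+2\eta\bar D_s.$$
Hence $\bar D_s=O(\delta/\varepsilon)=O(k\delta)$. In particular, $\nu_s(F_{\{v\}})\le2$.

Next fix $a$ and write $\alpha=\pi_v(a)$. Let $G'$ be obtained by removing all forbidden tuples that have value $a$ at $v$. This lowers $\Phi$ by at most $3\alpha\delta$, so
$$|\nu_u(I_{G'})|\le\exp(3\alpha\delta)\,\nu_s(I_{G'}).$$
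We have $\nu_t(I_{G'})=1+t\alpha D_t(v,a)$ and, by (9), $\nu_t(I_G\mid\xi_v=a)=1+t\bar D_t-D_t(v,a)$. Therefore
$$1=(1-\alpha)\nu_t(I_{G'})+\alpha\,\nu_t(I_G\mid\xi_v=a)+\alpha(1-t)D_t(v,a)-\alpha t\sum_{b\ne a}\pi_v(b)D_t(v,b).$$

Take absolute values at $t=u$ and subtract the identity at $t=s$. Both $\nu_s(I_{G'})$ and $\nu_s(I_G\mid\xi_v=a)$ are at most $\nu_s(F_{\{v\}})\le2$. We obtain
$$\alpha(\varepsilon-2\eta)D_s(v,a)\le\alpha\cdot O(\delta+\bar D_s).$$
So, for an absolute constant $C$,
$$D_s(v,a)\le\gamma:=Ck^2\delta=Cc/k\qquad\text{for all }v,a.\tag{10}$$

**Step 2: the maximiser satisfies a local lemma condition.** For an edge $e$ and an assignment $\sigma$ on $g_e$, let $U_{e,\sigma}$ be the event that all constraints other than $e$ are satisfied after overwriting by $\sigma$. This event does not depend on the variables in $g_e$.

Let $\sigma\in T_e$. By linearity, every other scope contains at most one variable of $g_e$. Hence $U_{e,\sigma}$ holds whenever $I_G$ holds and no $(v,\sigma_v)$ with $v\in g_e$ is blocked. By (10),
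$$\nu_s(U_{e,\sigma})\ge1-k\gamma\ge\tfrac12.$$

Fix $(v,a)$. For each $e$ with $v\in g_e$, and each $\sigma\in T_e$ with $\sigma_v=a$, consider the event
$$U_{e,\sigma}\cap\{\xi=\sigma\text{ on }g_e\setminus\{v\}\}.$$
On this event, resetting $\xi_v$ to $a$ violates exactly the constraint $e$, through the tuple $\sigma$. So these events are disjoint. They are all contained in the event defining $D_s(v,a)$. Thus
$$\sum_{e:\,v\in g_e}\mu_s(T_e\mid\xi_v=a)\le2\gamma,\qquad\text{and hence}\qquad\sum_{e:\,v\in g_e}\mu_s(T_e)\le2\gamma.\tag{11}$$

The usual local lemma induction now gives $\mu_s(F_B)\ge(1-4\gamma)\mu_s(F_{B\cup\{v\}})$ for $v\notin B$. Indeed, by downward induction on $B$,
$$\begin{aligned}\mu_s(F_{B\cup\{v\}})-\mu_s(F_B)&\le\sum_{e:\,v\in g_e}\mu_s(T_e)\,\mu_s(F_{B\cup g_e})\\&\le2\gamma(1-4\gamma)^{-k}\mu_s(F_{B\cup\{v\}})\le4\gamma\,\mu_s(F_{B\cup\{v\}}).\end{aligned}$$
Since $F_\varnothing=I_G$, it follows that
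$$\nu_s(F_B)\le(1-4\gamma)^{-|B|}\le2\qquad\text{for }|B|\le2k.\tag{12}$$

**Step 3: overwriting a scope has little effect.** Fix $e$ with $g=g_e\neq\varnothing$, and put $j=|g|$. Let $\sigma$ be any assignment on $g$, with $*$ allowed. Linearity, (11) and (12) give
$$\nu_s(F_g\setminus U_{e,\sigma})\le\sum_{v\in g}\ \sum_{h\ne e:\,v\in g_h}\mu_s(T_h\mid\xi_v=\sigma_v)\,\nu_s(F_{g\cup g_h})\le4j\gamma.$$
By (8), $\nu_t(U_{e,\sigma})=\nu_t(F_g)+O(j\gamma)$ for both values of $t$.

Substitute this into
$$1=\sum_{\sigma\notin T_e}\mu_t(\sigma)\,\nu_t(U_{e,\sigma}).$$
We have $\sum_\sigma\mu_t(\sigma)=1$ and $\sum_\sigma|\mu_t(\sigma)|\le(1+2\eta)^k\le2$. Also $|\mu_t(T_e)|\le4\gamma$ by (11). Hence $\nu_t(F_g)=1+O(j\gamma)$, and so
$$\nu_t(U_{e,\sigma})=1+O(j\gamma).\tag{13}$$

**Step 4: the maximiser is the original instance.** Suppose that $g_e\ne e$ and $\sigma\in T_e$. Then $j=|g_e|\ge1$, because $I_G\neq\varnothing$. Removing $\sigma$ from $T_e$ leaves $\Phi$ unchanged and multiplies the score by
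$$\frac{|1+\pi(\sigma)\,u^j\nu_u(U_{e,\sigma})|}{1+\pi(\sigma)\,s^j\nu_s(U_{e,\sigma})}.$$
By (13),
$$\operatorname{Re}\big(u^j\nu_u(U_{e,\sigma})\big)\ge1-2j\eta-O(j\gamma),\qquad s^j\nu_s(U_{e,\sigma})\le1-\tfrac12j\varepsilon+O(j\gamma).$$
Since $2\eta=\varepsilon/5$ and $\gamma/\varepsilon=10Cc$, the ratio exceeds $1$ when $c$ is small. This is a contradiction.

Thus $T_e=\varnothing$ whenever $g_e\ne e$. Resetting these scopes to $g_e=e$ does not change the score, so we may assume that $g_e=e$ for all $e$.

Suppose finally that $\sigma\in A_e\setminus T_e$. By (13), adding $\sigma$ to $T_e$ multiplies the score by at least $\exp(3\pi(\sigma))(1-2\pi(\sigma))$. This exceeds $1$ because $0<\pi(\sigma)\le\delta$, again a contradiction.

Hence $T_e=A_e$ for all $e$, and $P(u)=\mu_u(I_G)\ne0$. ∎

## 4. Algorithms and hardness: proof of Theorem C

**Algorithms.** We use Barvinok's interpolation method [Ba, §2.2], in the following form. Suppose that a polynomial $P$ of degree at most $n$, with $P(0)=1$, has no zeros in a fixed complex neighbourhood of $[0,1]$. Then $\log P(1)$ can be computed efficiently to additive error $\epsilon$ from the first $O(\log(n/\epsilon))$ Taylor coefficients of $\log P$ at $0$.

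Let $n=|V|$. In part 2 take $P(u)=P_H(xu)$, which is given by the formula in §1.2 with Bernoulli$(x)$ variables. Theorems A and B provide the required neighbourhood, except near $0$.

Near $0$, split each $J$ in the formula for $P$ into connected components. This writes $P$ as the partition function of a gas of disjoint connected vertex sets $U$, with weights of modulus at most $(2^\Delta|u|)^{|U|}$. Each vertex lies in at most $(\mathrm ek\Delta)^m$ connected sets of size $m$. The Kotecký–Preiss criterion [KP] therefore gives a zero-free disc depending only on $k$ and $\Delta$.

The coefficients are computed locally, following Patel and Regts [PR]. Let $P_W$ be the polynomial of the constraints contained in $W$. Then
$$\log P=\sum_{U\subseteq V}\varphi_U,\qquad \varphi_U=\sum_{W\subseteq U}(-1)^{|U\setminus W|}\log P_W.$$
The series $\varphi_U$ vanishes unless $U$ is connected. It is also divisible by $u^{|U|}$: if each variable is given its own parameter $u_v$, then $\varphi_U$ vanishes when $u_v=0$ for any $v\in U$. So the first $m$ coefficients can be computed by brute force over connected sets of size at most $m$, in time $\mathrm{poly}(n)\exp(O(m))$. This gives an FPTAS.

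**Hardness.** We combine the gadgets of [BGGGS] and [QW]. Put $j=k-\kappa$, so that $j=1$ or $j=\lfloor k/2\rfloor$. Given a $\Delta$-regular graph, replace each vertex by a block of $j$ vertices. Replace each edge by the union of its two blocks and $k-2j$ new vertices. The resulting hypergraph $H$ is $k$-uniform, has maximum degree $\Delta$, and is linear if $j=1$.

Put $y=x^j\le1/2$ and $\theta=x^{k-2j}$. Summing over the set $S$ of fully occupied blocks gives
$$P_H(x)=\sum_Sy^{|S|}(1-y)^{N-|S|}(1-\theta)^{e(S)},$$
where $N$ is the number of graph vertices and $e(S)$ counts graph edges inside $S$. This is an antiferromagnetic two-spin system. Its tree recursion is
$$f(R)=\frac y{1-y}\Big(1-\frac{\theta R}{1+R}\Big)^{\Delta-1}.$$
By Sly and Sun [SS], it has no FPRAS on $\Delta$-regular graphs, unless $\mathrm{NP}=\mathrm{RP}$, if $|f'(R)|>1$ at the positive fixed point $R$.

We have $R\le1$ and $|f'(R)|\ge(\Delta-1)\theta R/(1+R)^2$. Suppose that $|f'(R)|\le1$. Then
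$$(\Delta-1)\theta R\le4,\qquad(\Delta-1)\theta R/(1+R)\le2.$$
Since $1-a\ge4^{-a}$ on $[0,\frac12]$, the fixed point equation gives $R\ge y/16$. Hence $(\Delta-1)x^\kappa=(\Delta-1)\theta y\le64$, contrary to the hypothesis. ∎

## 5. The continuum: proof of Theorem D

We discretise at random, as was done for pair potentials in [FGKKP]. Put $\delta=1/(25k)$ and fix $t>0$ with $\Gamma(t)<\delta$.

Sample $Y_1,\dots,Y_N$ independently from $dy/|\Lambda|$. Given these points, make each $S\subseteq[N]$ with $2\le|S|\le k$ an edge independently, with probability $1-\exp(-\phi_{|S|}(Y_S))$. Let $H_N$ consist of the inclusion-minimal edges. Discarding the other edges does not change the independent sets. Put $x=t|\Lambda|/N$.

For a set $S$ of size $i\le\min(j-1,r)$, let $d_j(S)$ count the sampled edges of size $j$ containing $S$. Given $Y_S$, the variable $d_j(S)/\binom{N-i}{j-i}$ has mean at most $C_{j,i}/|\Lambda|^{j-i}$. As a function of the remaining points and the independent edge coins, it has bounded differences whose squares sum to $O(1/N)$. McDiarmid's inequality and a union bound show that, with probability tending to $1$,
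$$x^{j-i}d_j(S)\le \frac{C_{j,i}\,t^{j-i}}{(j-i)!}+o(1)\qquad\text{for all such }j\text{ and }S.$$

On this event we check the hypotheses of Proposition 1, with $r=\max(1,k-2)$.

* Since $r+1\ge k-1$, we have $w(e)\le x^{|e|-1}$. So the sum in (a) is at most $\Gamma(t)+o(1)$.
* In (b), minimality of $e$ implies $h\not\subseteq g$. So $S=h\cap g$ contains $v$ and has size $i\le\min(|h|-1,r)$. There are at most $\binom{r-1}{i-1}$ such sets of size $i$. Hence this sum is also at most $\Gamma(t)+o(1)$.

Both conditions persist when $x$ is decreased. As in the proof of Theorem A, for large $N$ we obtain
$$Z_{H_N}(z|\Lambda|/N)\ne0\qquad\text{for }|z|\le t,\quad|\arg z|\le\delta.$$

The coefficient of $z^n$ in this polynomial is $(|\Lambda|/N)^n$ times the number of independent $n$-sets. It is at most $|\Lambda|^n/n!$. Its mean converges to the corresponding coefficient of $Z_\Lambda$. Its variance tends to $0$, because disjoint $n$-sets behave independently.

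We can therefore choose a sequence of realisations, each zero-free in the sector, that converges locally uniformly to $Z_\Lambda$. Since $Z_\Lambda$ is entire and $Z_\Lambda(0)=1$, Hurwitz's theorem shows that $Z_\Lambda\ne0$ for $0<|z|<t$, $|\arg z|<\delta$. This proves the first assertion.

Now consider translation-invariant potentials and cubes $\Lambda\subset\mathbb R^d$. For $z>0$, repulsiveness gives $1\le Z_\Lambda\le\exp(z|\Lambda|)$, and $Z_{\Lambda\cup\Lambda'}\le Z_\Lambda Z_{\Lambda'}$ for disjoint sets. So the pressure exists for $z>0$ by subadditivity.

On $\mathcal S$, the functions $Z_\Lambda(z)^{1/|\Lambda|}$, taken positive on the real axis, are analytic, nonzero and bounded by $\exp|z|$. By the theorems of Vitali and Hurwitz, they converge locally uniformly to an analytic function without zeros. Its logarithm is the pressure. ∎

## 6. Divergence of the Mayer series: proof of Theorem E

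The idea is a version of Dyson's instability argument [Dy]. Let each close pair of particles weakly repel all distant particles. At negative density, this acts as an attraction within the pair, which makes the gas collapse. We make this rigorous using formal power series.

**A Baire category reduction.** For a symmetric translation-invariant function $W$ on $(\mathbb R^d)^3$, put
$$\|W\|=\sup|W|+\sup_y\int|W(0,y,y')|\,dy'+\iint|W(0,y,y')|\,dy\,dy'.$$
Let $\mathcal W_0$ be the cone of bounded, measurable, nonnegative, Euclidean-invariant three-body potentials of finite range that vanish on triples of diameter at most $1$. Its closure $\mathcal W$ in this norm is a complete metric space. Every member of $\mathcal W$ has finite $C_{3,1}$ and $C_{3,2}$.

The Mayer coefficients are
$$b_n(W)=\frac1{n!}\sum_{\mathfrak h}\int\prod_{S\in\mathfrak h}\big(\mathrm e^{-W(y_S)}-1\big)\,dy_2\cdots dy_n,\qquad y_1=0,$$
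where $\mathfrak h$ runs over connected $3$-uniform hypergraphs on $[n]$.

Order the edges of $\mathfrak h$ so that the first contains vertex $1$ and each later edge meets an earlier one. Integrating in reverse order bounds the integral of a product by the product of the norms of its factors. Also $\|\mathrm e^{-W}-\mathrm e^{-W'}\|\le\|W-W'\|$ on $\mathcal W$. Thus $b_n$ is finite and continuous on $\mathcal W$. By dominated convergence, it is the limit of the $n$th Taylor coefficient of $|\Lambda|^{-1}\log Z_\Lambda$ along cubes.

Suppose, for a contradiction, that $\sum b_n(W)z^n$ has positive radius of convergence for every $W\in\mathcal W$. By Baire's theorem, there are $W\in\mathcal W_0$ and $K<\infty$ such that $|b_n|\le K^n$ for all $n$, throughout a neighbourhood of $W$ in $\mathcal W$.

Let $\chi$ be the indicator of the closed unit ball. Let $\psi_L$ be the uniform probability density on $\{L\le|y|\le2L\}$. Summing over the permutations $(i,j,l)$ of $(1,2,3)$, put
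$$U_L(y_1,y_2,y_3)=\sum_{(i,j,l)}\chi(y_i-y_j)\,\psi_L(y_i-y_l).$$
For $L\ge2$ we have $U_L\in\mathcal W_0$, and $\|U_L\|$ is bounded uniformly in $L$. So for some $t_0>0$,
$$|b_n(W+tU_L)|\le K^n\qquad(n\ge1,\ 0\le t\le t_0,\ L\ge2).\tag{14}$$

**The limit $L\to\infty$.** Add the pair energy $\beta\sum_{i\ne j}\chi(y_i-y_j)$, summed over ordered pairs, to the interaction $W+tU_L$. Expand in powers of $\beta$ and $t$. The $n$th Mayer coefficient becomes $1/n!$ times a sum of integrals of connected diagrams on $[n]$. A diagram consists of

* a set of triples, each with weight $\mathrm e^{-W}-1$;
* a list of $a$ ordered pairs $(i,j)$, each with weight $-\beta\chi(y_i-y_j)$;
* a list of $b$ ordered triples $(i,j,l)$, each with weight $-t\chi(y_i-y_j)\psi_L(y_i-y_l)$.

It also carries the factor $1/(a!\,b!)$.

Call the factors $\psi_L$ *long links*, and all other factors *short*. Suppose that the short factors split $[n]$ into $m$ connected components. Then $b\ge m-1$. Integrating along a spanning tree of long links bounds the contribution of the diagram by
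$$C_n\,\|\psi_L\|_\infty^{\,b-m+1}\,\frac{|\beta|^a|t|^b}{a!\,b!},$$
with $C_n$ independent of $a$, $b$ and $L$. If $b=m-1$, the long links form a tree on the components. Each then integrates to $1$, so the integral is the product of the component integrals and does not depend on $L$.

There are at most $2^{n^3}n^{2a+3b}$ diagrams with given $a$ and $b$, so dominated convergence applies. As $L\to\infty$, the Mayer series converges coefficientwise to a formal series $M(z,\beta,t)$: the sum over the diagrams with $b=m-1$. It has two properties.

First, its coefficient of $z^n$ is a polynomial in $t$ of degree less than $n$. At $\beta=0$, this polynomial is bounded by $K^n$ on $[0,t_0]$, by (14). Bernstein's inequality for the growth of polynomials off an interval then bounds it by $(CK)^n$ for complex $|t|\le t_0$. Hence $M(z,0,t)$ converges near $(0,0)$.

Second,
$$\partial_tM=(z\,\partial_zM)(\partial_\beta M).\tag{15}$$
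Indeed, $\partial_t$ marks one ordered triple $(i,j,l)$. Cutting its long link splits the diagram into two diagrams of the same kind. One has a marked vertex $l$, and such diagrams are counted by $z\partial_zM$. The other has a marked factor $-\chi(y_i-y_j)$, and such diagrams are counted by $\partial_\beta M$. The cut is reversible and the integral factorises, which proves (15).

**Convergence in $\beta$.** Define the formal series $Q(z,\tau,t)=M(z,z\tau,t)/z$. Then $Q(0,\tau,t)=1$, and (15) becomes
$$Q_t=(Q+zQ_z-\tau Q_\tau)\,Q_\tau .$$
At the origin, the derivative of the right side with respect to $Q_\tau$ equals $1$. By the implicit function theorem, the equation takes the form
$$Q_\tau=\Psi(z,\tau,Q,Q_z,Q_t)$$
with $\Psi$ analytic. A formal solution of this equation is determined by $Q(z,0,t)$, and we have shown that this initial datum is analytic. By the Cauchy–Kovalevskaya theorem, $Q$ converges near the origin.

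Set $t=0$. The coefficient of $z^n\beta^a$ in $M(z,\beta,0)$ is the coefficient of $z^{n+a-1}\tau^a$ in $Q(z,\tau,0)$. It is therefore at most $C^{n+2a}$ in modulus, for some $C$. So there are $\beta_0>0$ and $C'$ such that the gas with three-body potential $W$ and attractive pair energy $-\beta_0\sum_{i\ne j}\chi(y_i-y_j)$ has Mayer coefficients $\tilde b_n$ with
$$|\tilde b_n|\le (C')^n.$$

**Collapse.** Let $R\ge1$ bound the range of $W$, and put this attractive gas on a torus of side $\ell=4nR$. Connected diagrams with $m\le n$ vertices cannot wrap around the torus. So the coefficient of $z^m$ in the formal logarithm of its partition function is $\ell^d\tilde b_m$.

Consequently, the coefficient of $z^n$ in the partition function equals that in $\exp(\ell^d\sum_m\tilde b_mz^m)$. Cauchy's estimate on the circle $|z|=1/(2C'\ell^d)$ bounds it by
$$\mathrm e\,(2C'\ell^d)^n=\exp(O(n\log n)).$$

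On the other hand, this coefficient is the integral of a positive Boltzmann factor, divided by $n!$. Restrict all $n$ particles to a fixed ball of diameter $1$ and volume $\omega$. There $W$ vanishes, so the coefficient is at least
$$\frac{\omega^n}{n!}\exp\big(\beta_0n(n-1)\big).$$
For large $n$ the two bounds contradict each other. Hence some $W\in\mathcal W$ has a Mayer series with radius of convergence zero.

**The virial series and the zeros.** Fix such a $W$. Let $\rho=\sum nb_nz^n$ be the formal density and $\mathsf p(\rho)$ the virial series. From $\rho=z\,\partial_z\mathsf p$ we get
$$z=\rho\exp\int_0^\rho\frac{\mathsf p'(\sigma)-1}{\sigma}\,d\sigma.$$
If $\mathsf p$ converged near $0$, inverting this relation would make $\rho(z)$ convergent, which it is not.

Finally, suppose that $Z_\Lambda$ had no zeros in a disc $|z|<R_0$ along a sequence of growing cubes. In this disc, $\operatorname{Re}\log Z_\Lambda\le R_0|\Lambda|$. The Borel–Carathéodory inequality would then give $|b_n|\le2R_0^{1-n}$, again a contradiction. ∎

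## References

* [Ba] A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer, 2016.
* [BB] F. Bencs, P. Buys, Optimal zero-free regions for the independence polynomial of bounded degree hypergraphs, *Random Struct. Algorithms* 66 (2025).
* [BGGGS] I. Bezáková, A. Galanis, L. A. Goldberg, H. Guo, D. Štefankovič, Approximation via correlation decay when strong spatial mixing fails, *SIAM J. Comput.* 48 (2019).
* [Dy] F. J. Dyson, Divergence of perturbation theory in quantum electrodynamics, *Phys. Rev.* 85 (1952).
* [FA] A. Frieze, M. Anastos, Randomly coloring simple hypergraphs with fewer colors, *Inform. Process. Lett.* 126 (2017).
* [FGKKP] T. Friedrich, A. Göbel, M. Katzmann, M. Krejca, M. Pappik, Using random graphs to sample repulsive Gibbs point processes with arbitrary-range potentials, arXiv:2204.01793.
* [FGW] W. Feng, H. Guo, J. Wang, Improved bounds for randomly colouring simple hypergraphs, arXiv:2202.05554.
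* [GGW] A. Galanis, H. Guo, J. Wang, Inapproximability of counting hypergraph colourings, arXiv:2107.05486.
* [GMPST] D. Galvin, G. McKinley, W. Perkins, M. Sarantis, P. Tetali, On the zeroes of hypergraph independence polynomials, *Combin. Probab. Comput.* 33 (2024).
* [Hå] J. Håstad, Almost optimal lower bounds for small depth circuits, STOC 1986.
* [HPP] T. Helmuth, M. Pappik, W. Perkins, Simple analyticity criteria for repulsive multi-body potentials, arXiv:2509.04287.
* [HSZ] J. Hermon, A. Sly, Y. Zhang, Rapid mixing of hypergraph independent sets, *Random Struct. Algorithms* 54 (2019).
* [KP] R. Kotecký, D. Preiss, Cluster expansion for abstract polymer models, *Comm. Math. Phys.* 103 (1986).
* [LWYY] J. Liu, C. Wang, Y. Yin, Y. Yu, Phase transitions via complex extensions of Markov chains, STOC 2025.
* [LWYZZ] H. Liu, C. Wang, Y. Yin, Y. Zhang, C. Zhou, A counting and sampling Lovász local lemma, arXiv:2608.08616.
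* [Mo] H. Moraal, The Kirkwood–Salsburg equation and the virial expansion for many-body potentials, *Phys. Lett. A* 59 (1976).
* [N1] J. P. Neumann, A multi-body Dobrushin–Sokal criterion, Part I, arXiv:2508.12078.
* [N2] J. P. Neumann, A multi-body Dobrushin–Sokal criterion, Part II, arXiv:2606.29404.
* [PR] V. Patel, G. Regts, Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials, *SIAM J. Comput.* 46 (2017).
* [PS] A. Procacci, B. Scoppola, The gas phase of continuous systems of hard spheres interacting via $n$-body potential, *Comm. Math. Phys.* 211 (2000).
* [QW] G. Qiu, J. Wang, Inapproximability of counting independent sets in linear hypergraphs, arXiv:2212.03072.
* [RS] A. L. Rebenko, G. V. Shchepan'uk, The convergence of cluster expansion for continuous systems with many-body interaction, *J. Stat. Phys.* 88 (1997).
* [Ru] D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.
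* [SS] A. Sly, N. Sun, Counting in two-spin models on $d$-regular graphs, *Ann. Probab.* 42 (2014).
* [Zh] S. Zhang, Hypergraph independence polynomials with a zero close to the origin, arXiv:2305.17822.
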